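\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\vp}{\varepsilon}
\newcommand{\n}{\noindent}
\newcommand{\ovl}{\overline}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem*{thmb}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title{Sobolev estimates which follow from global regularity of the
$\bar\partial$-Neumann operator in $\bb C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
On smooth bounded pseudoconvex domains in $\bb C^2$, global regularity of the
$\bar\partial$-Neumann operator implies the Sobolev estimates of order at most
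$1/2$, and no others. In particular, global regularity does not imply exact
regularity in dimension two. It does force the Diederich--Forn\ae ss index to
exceed $1/2$, and it fails whenever the boundary contains an analytic annulus with
enough winding.
\end{abstract}

\bigskip
\bigskip
Denote by $N$ the $\bar\partial$-Neumann operator on $(0,1)$-forms, and by $B$ the
Bergman projection, of a smooth bounded pseudoconvex domain $\Omega$. These operators
are called globally regular if they preserve smoothness up to the boundary, and exactly
regular if they are bounded on the Sobolev space $W^s(\Omega)$ for every $s\ge0$. The
first property is the one needed to extend biholomorphic maps to the boundary
([\ref{BL}]), but the standard methods all deliver the second. This is true of
compactness ([\ref{KN}]), whether it comes from potential theory or from the complex
tangential flows of [\ref{St1}]. It is also true of the vector field method
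([\ref{BS2}]) and of the results for Diederich--Forn\ae ss index one ([\ref{LS}]). The
survey [\ref{St3}] notes the lack of any example that separates the two notions. For
background, see [\ref{CS}] and [\ref{St2}].

Much less is understood about what global regularity implies. On the worm domains of
[\ref{DF}], Barrett showed that $B$ is unbounded on $W^s$ once $s$ reaches $\pi$ divided
by the total winding ([\ref{Ba}]). Christ then showed that global regularity fails there
as well ([\ref{Ch}]). His argument uses a priori estimates at arbitrarily high Sobolev
levels, which come from the special structure of the worm. For a general domain one
knows that $B$ is bounded on $W^s$ when $s$ is less than half the
Diederich--Forn\ae ss index ([\ref{BC}]; see also [\ref{K2}]), but this index can be
arbitrarily small.

In this paper, we determine which Sobolev estimates are consequences of global
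regularity in $\bb C^2$. The positive half of the answer gives an obstruction to global
regularity that applies to every domain. The negative half rests on a new way of proving
global regularity. It uses complex tangential flows, but it needs the gain familiar from
compactness only on a positive proportion of the frequency scales.

\bigskip

The Diederich--Forn\ae ss index $DF(\Omega)$ is the supremum of the $\eta\in(0,1)$ for
which some smooth defining function $r$ makes $-(-r)^\eta$ strictly plurisubharmonic in
$\Omega$ near the boundary. In $\bb C^2$, the operator $N$ is globally regular, or
bounded on $W^s$ for a given $s$, if and only if $B$ is ([\ref{BS1}]; the projections at
the higher form levels are automatically regular). We therefore work with $B$.

\begin{thmb}
{\rm(a)} Let $\Omega$ be a smooth bounded pseudoconvex domain in $\bb C^2$ whose
$\bar\partial$-Neumann operator is globally regular. Then $N$ and $B$ are bounded on
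$W^s$ for $0\le s\le1/2$, and $DF(\Omega)>1/2$.

{\rm(b)} For every $s>1/2$ there is a smooth bounded pseudoconvex domain in $\bb C^2$ on
which $N$ and $B$ are globally regular, but neither is bounded on $W^s$.
\end{thmb}

Part (b) settles the relation between the two kinds of regularity in dimension two.

\begin{cor}\label{cor1}
Global regularity of the $\bar\partial$-Neumann operator does not imply exact regularity
for smooth bounded pseudoconvex domains in $\bb C^2$.
\end{cor}

The proof of (a) also gives a geometric obstruction. The D'Angelo form, whose definition
is recalled below, is closed on a complex curve in the boundary, and its periods do not
depend on the defining function ([\ref{BS2}]).

\begin{cor}\label{cor2}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\bb C^2$. Suppose that $b\Omega$
contains a holomorphically embedded copy of the annulus
$\{\zeta\in\bb C/i\bb Z\mid0<\re\zeta<\ell\}$, on which the D'Angelo form has period
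$\beta$. If $\ell|\beta|>\pi$, then $N$ is not globally regular.
\end{cor}

\medskip

\begin{rem}\label{rem1}
Corollary \ref{cor2} makes no assumption on the rest of the boundary. On a worm,
$\ell|\beta|$ is the total winding, so we obtain a different proof of Christ's theorem
when the winding exceeds $\pi$. We do not recover that theorem for small winding, and we
do not know whether every nonzero period obstructs global regularity. Our proofs use
throughout that the complex tangent space is a line; we make no claim in higher
dimensions.
\end{rem}

\begin{rem}\label{rem2}
The domains in (b) are small perturbations of a worm with a Levi-flat piece. We punch
into this piece infinitely many strictly pseudoconvex holes of small total capacity.
Perforations of this kind, and the Aharonov--Bohm effect of the holes, appear for Hartogs
domains in the work of Matheos ([\ref{M}]) and of Christ and Fu ([\ref{CF}]) on
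compactness. Here the holes interact with the winding, which doubles the frequency with
each turn around the annulus. At every frequency, the holes have blocked a positive
proportion of the preceding turns; this gives global regularity. At special frequencies,
they are invisible for many consecutive turns; this destroys exact regularity. The first
statement comes from the counting argument of Erd\H os and Kahane for Bernoulli
convolutions ([\ref{E}], [\ref{Ka}]). The second is exploited by passing to a
high-frequency limit, in the spirit of [\ref{Ba}].
\end{rem}

\bigskip

The proof of the theorem takes place on the boundary. There, $B$ is governed at each
Sobolev level by an operator that is close to a real sum of squares. For (a), the
Hahn--Banach theorem gives an alternative: either one of these operators has a positive
strict supersolution, or a positive measure solves the adjoint equation. Global regularity
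forces such a measure to be a function, and the maximum principle excludes that. The
supersolution then yields all the assertions. We first set up the boundary calculus, then
prove (a) and Corollary \ref{cor2}, and finally construct the domains in (b).

Put $M=b\Omega$. Choose a defining function $\rho$ with $|\rho_z|^2+|\rho_w|^2=1$ on $M$,
and set
\[
L=\rho_w\partial_z-\rho_z\partial_w=X_1+iX_2,\qquad
L_2=\ovl{\rho_z}\,\partial_z+\ovl{\rho_w}\,\partial_w,\qquad T=i(L_2-\bar L_2).
\]
The real fields $X_1,X_2$ are divergence free for surface measure, so $L^*=-\bar L$. The
real form $\theta=-i\partial\rho|_M$ annihilates $L$, and $\theta(T)=1$. The D'Angelo form
is the negative of the Lie derivative of $\theta$ along $T$. With $\Hess$ denoting the
complex Hessian, the Levi form and the value of the D'Angelo form on $L$ are
\[
\lambda=\Hess\rho(L,L)\ge0,\qquad
\omega=\omega_1+i\omega_2=\theta([T,L])=\Hess\rho(L,L_2).
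\]
Let $\Sigma=\{\lambda=0\}$. Note that $d\lambda=0$ on $\Sigma$. Applying $\bar L$ to the
coefficients of $L$ gives the vector $\bar\omega L-\lambda L_2$. Hence
\begin{equation}\label{eq1}
\Hess f(L,L)=(\bar L-\bar\omega)Lf+\lambda L_2f .
\end{equation}
For real $\kappa$, define
\[
D_\kappa=-(\bar L+(\kappa-1)\bar\omega)(L+\kappa\omega),\qquad
\Delta_\kappa=\sum_{i=1}^2(X_i+(\kappa-1)\omega_i)(X_i+\kappa\omega_i).
\]
Then $-\Delta_\kappa$ is the real part of $D_\kappa$, and
$D_\kappa^*=D_{1-\kappa}$, $\Delta_\kappa^*=\Delta_{1-\kappa}$. Since \eqref{eq1} is real
for real $f$, the imaginary part of $D_0$ is $-\lambda T/2$. Taking adjoints gives that of
$D_1$, and the imaginary part is affine in $\kappa$. Thus
\begin{equation}\label{eq2}
D_\kappa=-\Delta_\kappa-\tfrac i2\lambda T-\tfrac{i\kappa}2\operatorname{div}(\lambda T),
\qquad [L,\bar L]=-i\lambda T+\omega\bar L-\bar\omega L .
\end{equation}
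Fix a constant $C$ so that $q_0=C-|z|^2-|w|^2$ is positive on $M$. By \eqref{eq1},
$\Delta_0q_0=-1+O(\lambda)$.

Let $\cl P$ be the Poisson operator of $\Omega$, and $E=\cl P^*\cl P$. This is a positive,
invertible, elliptic pseudodifferential operator on $M$, and $\Lambda=(2E)^{-1}$ has
principal symbol $|\xi|$ (see [\ref{BdM}]). We write $H^\sigma$ for the Sobolev spaces on
$M$, $\|\cdot\|_\sigma$ for their norms, and $\|\cdot\|=\|\cdot\|_0$. Put
\[
\cl H^\sigma=\{u\in H^\sigma\mid Lu,\bar Lu\in H^\sigma\},\qquad
\cl K^\sigma=(\cl H^{-\sigma})'=H^\sigma+LH^\sigma+\bar LH^\sigma ,
\]
and omit the superscript when $\sigma=0$. Smooth functions are dense in these spaces, by
Friedrichs' lemma. The classical pseudodifferential operators of order $m$ form the class
$\Psi^m$. The letter $\cl X$ stands for any of $L$, $\bar L$, $I$, and an expression like
$\cl X\Psi^m\cl X$ denotes finite sums of such products. These map $\cl H^\sigma$ to
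$\cl K^{\sigma-m}$.

The characteristic set of $L$ is $\Gamma=\Gamma^+\cup\Gamma^-$, where $\Gamma^\pm$
consists of the positive multiples of $\pm\theta$. On it, $|\xi|=|\xi(T)|$. We fix
$\Pi\in\Psi^0$, equal to $I$ microlocally near $\Gamma^+$ and microsupported in
$\{\xi(T)>0\}$. We let $\Pi_1$ be another such cutoff, equal to $I$ near the microsupport
of $\Pi$. With $l$ a large integer, put $|u|_*=\|(I-\Pi_1)u\|_1+\|u\|_{-l}$. We use the
following five facts.

\smallskip
\n(i) An operator in $\Psi^m$ whose principal symbol vanishes on $\Gamma$ lies in
$\Psi^{m-1}\cl X$. If the symbol vanishes to second order, the operator lies in
$\Psi^{m-2}\cl X\cl X+\Psi^{m-1}$. This is because the symbols of $X_1,X_2$ are defining
functions for $\Gamma$.

\smallskip
\n(ii) $\lambda\Psi^m\subset\cl X\Psi^{m-1}\cl X$, because $\lambda T\in\cl X\cl X$ by
\eqref{eq2}. In particular,
$\|\lambda u\|_{1/2}^2\le C\la\Lambda\lambda u,\lambda u\ra\le C\|u\|_{\cl H}^2$.

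\smallskip
\n(iii) An operator in $\Psi^0$ whose principal symbol vanishes on $\Gamma|_\Sigma$ is
compact from $\cl H$ to $L^2$. Indeed, approximate the symbol uniformly by symbols that
vanish near $\Gamma|_\Sigma$. The corresponding operators map $\cl H$ to $H^{1/2}$, by
ellipticity and the subelliptic estimate at strictly pseudoconvex points.

\smallskip
\n(iv) For smooth $\varpi>0$ and $\vp>0$,
\[
\re\la\varpi\lambda(-iT)u,u\ra\ge-\vp\|u\|_{\cl H}^2-C_\vp|u|_*^2 .
\]
To see this, take $S\in\Psi^{1/2}$ with symbol $\xi(T)^{1/2}$ near the microsupport of
$\Pi_1$. There, $\varpi\lambda(-iT)-S^*\varpi\lambda S$ is an operator as in (iii).

\smallskip
\n(v) $\Lambda^\sigma L\Lambda^{-\sigma}-L-\sigma\omega\in\Psi^{-1}\cl X$, and likewise
for $\bar L$ and $\bar\omega$. This follows from (i), since $[L,T]\equiv-\omega T$ modulo
$X_1,X_2$. Consequently, the operator $A=-\bar L\Lambda L$ satisfies
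\begin{equation}\label{eq3}
\Lambda^{\kappa-1}A\Lambda^{-\kappa}-D_\kappa\in\cl X\Psi^{-1}\cl X .
\end{equation}

The first lemma is a form of Kohn's microlocal estimate ([\ref{K1}]).

\begin{lem}\label{lem1}
{\rm(a)} $\|u\|_{\cl H}\le C(\|(L+K)u\|+|u|_*)$, uniformly for $K$ in a bounded set of
operators of order $0$ and type $(1,0)$.

{\rm(b)} If $v\in H^{-l}$ and $Lv\in H^\sigma$, then
$\|\Pi v\|_{\cl H^\sigma}\le C(\|Lv\|_\sigma+\|v\|_{-l})$.
\end{lem}

\begin{proof}
Let $\psi=-\mu q_0$, $u'=e^\psi u$, and $Y=e^\psi Le^{-\psi}$. By \eqref{eq2},
\[
[Y^*,Y]=-i\lambda T-\omega Y^*-\bar\omega Y+2\mu(1+O(\lambda)).
\]
Insert this into $\|Yu'\|^2=\|Y^*u'\|^2+\la[Y^*,Y]u',u'\ra$, and use (iii) and (iv). For
large $\mu$ we get
\[
\tfrac12\|Y^*u'\|^2+\mu\|u'\|^2\le2\|Yu'\|^2+\vp\|u\|_{\cl H}^2+C_{\vp,\mu}|u|_*^2 .
\]
Also $\|Yu'\|\le\|e^\psi(L+K)u\|+C\|u'\|+C_\mu\|u\|_{-1}$, with $C$ independent of $\mu$.
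Fixing $\mu$ large and then $\vp$ small gives (a).

For (b), let $J=\Lambda^\sigma(1+\delta\Lambda)^{-k}$ with $k$ large. Apply (a) to
$u=J\Pi v$ and $K=JLJ^{-1}-L$, and let $\delta\to0$. The term $[L,\Pi]v$ is controlled
because $L$ is elliptic off $\Gamma$.
\end{proof}

We also need the Sobolev solvability of $\bar\partial_b$ ([\ref{BSh}], [\ref{K1}]; see
[\ref{CS}], Chapter 9). Let $k\ge0$ be an integer. If $F\in H^k$ and $\int_MFh=0$ for all
smooth CR functions $h$, then
\begin{equation}\label{eq4}
F=\bar Lg,\qquad\|g\|_k\le C\|F\|_k .
\end{equation}
By conjugation, the same holds for $L$ when $F$ is orthogonal to the smooth CR functions.

The operator $\cl P$ identifies $H^{s-1/2}$ with the harmonic functions in $W^s(\Omega)$,
and the projection $\cl PE^{-1}\cl P^*$ onto harmonic functions is exactly regular. It
therefore suffices to study $B_b=\cl P^{-1}B\cl P$. This is the projection of $H^{-1/2}$
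onto the CR distributions that is orthogonal for $\la E\,\cdot,\cdot\ra$. If $B$ is
bounded on $W^s$, then $B_b$ is bounded on $H^{-1/2+s}$ and, by duality, on
$H^{-1/2-s}$. Recall that CR distributions have their wave front set in $\Gamma^+$. If $f$
is smooth, \eqref{eq4} applied to $E(f-B_bf)$ gives $v\in L^2$ with
\begin{equation}\label{eq5}
f-B_bf=\Lambda Lv,\qquad Av=-\bar Lf,\qquad\|v\|\le C\|f\|_{-1/2}.
\end{equation}

Global regularity enters through the next lemma. The point is that $v$ may be an
arbitrary distribution.

\begin{lem}\label{lem2}
Assume that $B$ is globally regular and bounded on $W^{|\kappa-1/2|}$. If $v\in H^{-l}$
and $A\Pi v\in\cl K^{\kappa-1}$, then $\Pi v\in\cl H^\kappa$, and
\[
\|\Pi v\|_{\cl H^\kappa}\le C\big(\|A\Pi v\|_{\cl K^{\kappa-1}}+\|v\|_{-l}\big).
\]
\end{lem}

\begin{proof}
Put $f=\Lambda L\Pi v$ and $F=\bar Lf$, and fix an integer $k\ge|\kappa|+1$. By Lemma
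\ref{lem1}(b), applied with the cutoff $\Pi_1$, smooth $\phi$ satisfy
\[
|\la F,\Pi_1\phi\ra|\le C\|F\|_{\cl K^{\kappa-1}}(\|L\phi\|_{1-\kappa}+\|\phi\|_{-k}).
\]
By the Hahn--Banach theorem, $\Pi_1^*F\in\bar LH^{\kappa-1}+H^k$. Moreover,
$(I-\Pi_1^*)F$ is a smoothing operator applied to $v$. So there is $g_1\in H^{\kappa-1}$
with $\bar L(f-g_1)\in H^k$. By \eqref{eq4}, there is then $g\in H^{\kappa-1}$ with
$\bar Lg=\bar Lf$, and its norm is bounded by the right-hand side of the asserted
estimate.

Now $h=f-g$ is a CR distribution. Let $\phi$ be smooth. Then $B_b\phi$ is smooth. By
\eqref{eq4}, $E(\phi-B_b\phi)=L\psi$, where $\psi$ has as many derivatives as we wish.
Hence $\la Eh,\phi-B_b\phi\ra=0$. Also $\la Ef,B_b\phi\ra=\frac12\la L\Pi v,B_b\phi\ra=0$.
Therefore
\[
|\la Eh,\phi\ra|=|\la Eg,B_b\phi\ra|\le C\|g\|_{\kappa-1}\|\phi\|_{-\kappa}.
\]
It follows that $\|f\|_{\kappa-1}\le C\|g\|_{\kappa-1}$. This bounds $\|L\Pi v\|_\kappa$,
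and Lemma \ref{lem1}(b) finishes the proof.
\end{proof}

Our last preliminary is an embedding. Near any point of $M$, one of the two holomorphic
coordinates, say $z=x+iy$, has $Lz\ne0$. In coordinates $(z,t)$ on $M$, the fields
$X_1,X_2$ have the same span as two fields $\partial_x+a_1\partial_t$,
$\partial_y+a_2\partial_t$. For $u$ supported in such a patch and $2\le p<\infty$, put
$G_p(z)=\|u(z,\cdot)\|_{L^p}$. Differentiating $G_p^p$ and integrating by parts in $t$
gives
\begin{equation}\label{eq6}
|\nabla G_p(z)|\le C\sum\|\cl Xu(z,\cdot)\|_{L^p}.
\end{equation}
Thus $G_2\in W^{1,2}(\bb R^2)$ when $u\in\cl H$. Since $H^{1/2}(\bb R)\subset L^p$ and
$W^{1,2}(\bb R^2)\subset L^p$, we also get $\cl H^{1/2}\subset L^p(M)$ for
every $p<\infty$.

\bigskip

We now prove (a). The main step is the following lemma.

\begin{lem}\label{lem3}
If $B$ is globally regular, there is a smooth function $q_1>0$ on $M$ with
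$\Delta_1q_1<0$ on $\Sigma$.
\end{lem}

\begin{proof}
Let $\cl N$ be the Dirichlet-to-Neumann operator of $\Omega$. It is self-adjoint and has
principal symbol $|\xi|$. Consider the real operators
\[
Pu=-\Delta_0u+\lambda(\tfrac12\cl N+C_0)u,\qquad
P^*u=-\Delta_1u+(\tfrac12\cl N+C_0)(\lambda u).
\]
Fix $C_0$ so large that $Pq_0>0$ on $M$. If $u\ge0$ vanishes at a point, then
$\cl Nu$, $Pu$ and $P^*u$ are all $\le0$ at that point. Let $D$ be $P$ or $P^*$, let
$q>0$, and let $\Phi$ be smooth and convex. Applying this observation to $q$ times the
difference between $\Phi(g)$ and a tangent line gives Kato's inequality
\begin{equation}\label{eq7}
D(q\Phi(g))\le\Phi'(g)D(qg)+\big(\Phi(g)-g\Phi'(g)\big)Dq .
\end{equation}

Suppose first that $P^*v>0$ for some smooth real $v$. Use \eqref{eq7} with $D=P^*$, $q=1$,
$g=v$, and with decreasing functions $\Phi$ that approximate $\max(-v,0)$. Integrating
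against $q_0$ gives $\int\max(-v,0)Pq_0\le0$. So $v\ge0$, and then $v>0$, because
$P^*v\le0$ at a zero of $v$. On $\Sigma$ we have $\cl N(\lambda v)\le0$, whence
$-\Delta_1v\ge P^*v>0$. In this case $q_1=v$ will do.

Otherwise the range of $P^*$ misses the open cone of positive continuous functions. By the
Hahn--Banach theorem, there is then a positive measure $m\ne0$ with $Pm=0$. We show that
this is impossible.

First, $m\in H^{-1/2-\vp}$ for every $\vp>0$. Let $b\ge0$ be a cutoff in a patch with
coordinates $(z,t)$ as above. For a function $f$ of $z$ and any $\gamma>0$,
\[
P^*(bf)=-b|Lz|^2f_{z\bar z}+O(\|f\|_{C^{1,\gamma}})
\]
uniformly on $M$. So the image $\mu$ of $b|Lz|^2m$ in the $z$-plane satisfies
$|\int f_{z\bar z}\,d\mu|\le C\|f\|_{C^{1,\gamma}}$. For $p>2$, solving Poisson's equation
takes $L^p$ to $C^{1,1-2/p}$. Hence $\mu$ has a density in $L^{p'}$ for every $p>2$. If
$1-2/p<\vp$, the Fourier transform in $t$ and the Sobolev embedding in $z$ give
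$\|\sup_t|g|\|_{L^p_z}\le C\|g\|_{1/2+\vp}$ for $g$ supported in the patch. The claim
follows.

Next, $\lambda\cl N-\Lambda^{1/2}\lambda\Lambda^{1/2}\in\Psi^0$, so
$\re\la Pu,u\ra\ge c\|u\|_{\cl H}^2-C\|u\|^2$. Conjugation by
$J=\Lambda^{-1/2-\vp}(1+\delta\Lambda)^{-2}$ changes $P$ by an operator that is bounded
from $\cl H$ to $L^2$, uniformly in $\delta$. Taking $u=Jm$ and letting $\delta\to0$, we
find that $m\in\cl H^{-1/2-\vp}$.

The operator $P$ is elliptic off $\Gamma$, and $m$ is real. Hence $P\Pi m$ and
$m-\Pi m-\ovl{\Pi m}$ are smooth. By \eqref{eq2},
\[
(P-D_0)\Pi=\tfrac12\lambda(\cl N+iT)\Pi+C_0\lambda\Pi .
\]
The symbol $|\xi|-\xi(T)$ vanishes to second order on $\Gamma^+$. So (i), (ii) and
\eqref{eq3} show that
\[
(P-\Lambda^{-1}A)\Pi\in\cl X\Psi^{-1}\cl X .
\]
Consequently, $m\in\cl H^\sigma$ implies $A\Pi m\in\cl K^\sigma$. By [\ref{BC}], $B$ is
bounded on $W^\vp$ for small $\vp$. Lemma \ref{lem2} with $\kappa=1/2-\vp$ thus gives
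$m\in\cl H^{1/2-\vp}$. A second application, with $\kappa=1/2$, gives $m\in\cl H^{1/2}$.

Finally, use \eqref{eq7} with $D=P$, $q=q_0$ and $\Phi(g)=g^p$, where $p$ is an even
integer, and integrate over $M$:
\begin{equation}\label{eq8}
\int g^p\big((p-1)Pq_0+q_0P^*1\big)\le p\int g^{p-1}P(q_0g).
\end{equation}
For large $p$, the left-hand side is at least $\int g^p$. Take $q_0g=J_km$, where the
$J_k$ are real Friedrichs mollifiers. These functions are bounded in $\cl H^{1/2}$, hence
in $L^{2p-2}$. The functions $PJ_km=[P,J_k]m$ are bounded in $H^{1/2}$ and tend weakly to
zero, so they tend to zero in $L^2$. Now \eqref{eq8} gives $m=0$, a contradiction.
\end{proof}

The assertion about the index follows from the boundary criterion of Liu and Yum
([\ref{L}], [\ref{Y}]; see [\ref{AY}], Theorem 1). In our notation it reads as follows.
If $q>0$ is smooth, and $\omega'=\omega+Lq/q$ satisfies
\[
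-(\bar L-\bar\omega)\omega'>\frac\eta{1-\eta}|\omega'|^2\quad\hbox{on }\Sigma,
\]
then $DF(\Omega)\ge\eta$. On $\Sigma$ we have
$\Delta_1q/q=(\bar L-\bar\omega)\omega'+|\omega'|^2$. Since $\Sigma$ is compact, $q=q_1$
satisfies the inequality for some $\eta>1/2$.

For the Sobolev estimate, put $\varpi=q_0/q_1$. Expand $\Delta_1(|u|^2/q_1)$ and integrate
against $q_0$. The result is
\[
-\re\la\Delta_1u,\varpi u\ra=\int q_0q_1\sum_i|X_i(u/q_1)|^2
-\frac12\int\varpi|u|^2\Big(\frac{\Delta_0q_0}{q_0}+\frac{\Delta_1q_1}{q_1}\Big).
\]
The last parenthesis is negative on $\Sigma$. By \eqref{eq2}, (iii) and (iv), we get
$\re\la D_1u,\varpi u\ra\ge c\|u\|_{\cl H}^2-C|u|_*^2$. Operators in
$\cl X\Psi^{-1}\cl X$ are compact from $\cl H$ to $\cl K$, so \eqref{eq3} gives
\begin{equation}\label{eq9}
\|u\|_{\cl H}\le C(\|A\Lambda^{-1}u\|_{\cl K}+|u|_*).
\end{equation}

Let $f$ be smooth, and take $v$ from \eqref{eq5}. Then $\Pi v$ is smooth, by global
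regularity and Lemma \ref{lem1}(b). Since $A$ is elliptic of order three off $\Gamma$,
\[
\|A\Pi v\|_{\cl K}+\|[\Pi,\Lambda L]v\|\le C\|f\| .
\]
Applying \eqref{eq9} to $u=\Lambda\Pi v$ gives $\|\Lambda L\Pi v\|\le C\|f\|$, and so
$\|\Pi B_bf\|\le C\|f\|$. Because $B_bf$ is a CR function, also
$\|(I-\Pi)B_bf\|\le C\|f\|_{-1/2}$. Thus $B_b$ is bounded on $L^2(M)$, which means that $B$
is bounded on $W^{1/2}(\Omega)$. Interpolation completes the proof of (a).

To prove Corollary \ref{cor2}, suppose that $N$ is globally regular. The annulus lies in
$\Sigma$. On its universal cover, with coordinate $\zeta=x+iy$, let $h$ be a primitive of
the D'Angelo form, so that $h(\zeta+i)=h(\zeta)+\beta$. There,
$\Delta_1q_1=e^{-h}\Delta_0(e^hq_1)$, and $\Delta_0$ is a positive multiple of the
Laplacian by \eqref{eq1}. So $V=e^hq_1$ is positive and superharmonic. The function
$f(x)=\int_0^1Ve^{-\beta y}\,dy$ is then positive and satisfies $f''+\beta^2f<0$ on
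$(0,\ell)$. Sturm's comparison theorem gives $\ell|\beta|\le\pi$.

\bigskip

We turn to (b). By interpolation, we may assume that $s=1/2+\nu$ with $0<\nu<1$. Put
$\beta=\log2$, and fix an integer $R$ with $2R\beta\nu>\pi$. Use the coordinate
$\zeta=x+iy\in\bb C/i\bb Z$, where $z=e^{2\pi\zeta}$, and write
\[
t+i\eta=we^{-i\beta x},\qquad r=|w|^2 .
\]
Let $\chi$ be the smooth function with $\chi(r)=0$ for $r\le1$ and
$\chi'(r)=\exp(2r-1/(r-1))$ for $r>1$. Let $\vartheta$ be the smooth even function with
$\vartheta(x)=0$ for $|x|\le R$ and $\vartheta''(x)=\exp(-1/(|x|-R))$ for $|x|>R$. Then
$\chi''\ge2\chi'$ and $\vartheta'^2\le2\vartheta\vartheta''$. Our domain is
\[
\Omega=\{\eta>\chi(r)+\vartheta(x)+\phi(\zeta)\},
\]
where $\phi$ is a small real function with compact support, to be chosen below. Let $F$ be
the part of $M$ where $|x|\le R$ and $r\le1$. We call the two surfaces $|x|=R$ and $r=1$
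the edges of $F$.

Put $\psi=\vartheta+\phi$, $p_1=(t-i\eta)\chi'+i/2$ and $p_2=\psi_\zeta+\beta t/2$. Up to
a unimodular factor, $p_1$ and $p_2$ are the $w$- and $\zeta$-derivatives of
$\chi+\psi-\eta$. The Levi form of this defining function is
\begin{equation}\label{eq10}
\cl L=\Big(\psi_{\zeta\bar\zeta}+\frac{\beta^2\eta}4\Big)|p_1|^2
-\frac\beta2\re(p_1\bar p_2)+(\chi'+r\chi'')|p_2|^2 .
\end{equation}

Consider first $\phi=0$. The set $\Omega$ is bounded, and it is connected because its
fibers are convex. Its boundary is smooth. Indeed, $p_1=p_2=0$ would give $t=0$,
$\vartheta=0$ and $\eta\chi'=1/2$, and hence the absurd inequality
$0<\eta=\chi(\eta^2)\le\eta^2\chi'=\eta/2$.

Off $F$ we have $\eta>0$, and we claim that $\cl L>0$ there. Note that
$|p_1|^2=t^2\chi'^2+(\frac12-\eta\chi')^2$. If $\eta\chi'\le1/4$, then $|p_1|^2\ge1/16$
and $\vartheta\chi'\le1/4$, so
\[
\cl L=\tfrac14(\vartheta''+\beta^2\eta)|p_1|^2+\tfrac12\vartheta'\chi'p_2+r\chi''p_2^2
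\ge\frac{\vartheta''+\beta^2\eta}{64}-\frac{\vartheta'^2\chi'^2}{16\chi''}
\ge\frac{\beta^2\eta}{64},
\]
where the term with $\chi''$ in the denominator is absent if $r\le1$. If $\eta\chi'>1/4$,
then $\cl L\ge\chi'(p_2-\beta t/4)^2+r\chi''p_2^2$. This is positive unless $p_2=0$, and in
that case $\cl L\ge\beta^2\eta|p_1|^2/4>0$.

For small $\phi$, the boundary therefore stays smooth, and it stays strictly pseudoconvex
outside a small neighborhood $U$ of $F$. In $U$, \eqref{eq10} gives
\[
16\cl L=\cl D\phi+\vartheta''+\beta^2\vartheta+16r\chi''|p_2|^2+O(\chi+\chi'),
\qquad\cl D=\partial_x^2+(\partial_y+\beta)^2 .
\]
Where $r>1$ in $U$, $|p_2|\ge\beta/4$, and $\chi+\chi'$ is much smaller than $\chi''$. So
if $\cl D\phi\ge0$ for $|x|\le R+1$, then $\Omega$ is pseudoconvex, and
\begin{equation}\label{eq11}
\lambda\hbox{ is comparable to }\cl D\phi+\vartheta''+\chi''\hbox{ in }U.
\end{equation}

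The choice of $\phi$ uses the counting argument mentioned in Remark \ref{rem2}.

\begin{lem}\label{lem4}
There is $c_1>0$ such that for all large integers $n$ some
$\gamma\in[1,2]\cap2^{-n}\bb Z$ has the following property. For each $\mu\in[1,2]$, at
least $c_1n$ of the integers $0\le k<n$ satisfy
\[
\dist(2^k\mu,\bb Z)\ge1/8\qquad\hbox{or}\qquad\dist(2^k\gamma\mu,\bb Z)\ge1/8 .
\]
\end{lem}

\begin{proof}
Call $\mu\in[1,4]$ sparse if $\dist(2^k\mu,\bb Z)\ge1/8$ for fewer than $c_1n$ of these
$k$. Let $K_k$ be an integer nearest to $2^k\mu$. Then $K_{k+1}-2K_k\in\{-1,0,1\}$, and
this difference is zero when $\dist(2^k\mu,\bb Z)<1/8$. Hence sparse numbers give at most
$4\sum_{i<c_1n}\binom ni3^i$ values of $K_n$. This is at most $2^{n/4}$ if $c_1$ is small
and $n$ is large. The quotients of two sparse numbers are therefore covered by $2^{n/2}$
intervals of length $C2^{-n}$. These cannot contain all of $[1,2]\cap2^{-n}\bb Z$.
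\end{proof}

For $j\ge j_0$, with $j_0$ large, put
\[
n_j=6^j,\qquad\vp_j=2^{-n_j},\qquad r_j=2^{-5^j},\qquad
m_{j,1}=\vp_j,\qquad m_{j,2}=\gamma_j\vp_j ,
\]
where $\gamma_j$ comes from Lemma \ref{lem4} with $n=n_j/2$. Let $I_1=[1/8,3/8]$ and
$I_2=[5/8,7/8]$. We define holes by induction on their generation $j$. Let $Q$ be a dyadic
square of side $2^{-j}$ in $[-R,R]\times I_i$, with center $c_Q$. Retain $Q$ if the disc
of radius $2^{-j}/4$ about $c_Q$ misses the closures of all earlier holes. In that case,
the open disc $O_Q$ of radius $r_j$ about $c_Q$ is a hole of generation $j$, with mass
$m_Q=m_{j,i}$. The holes have disjoint closures, and there are $O(4^j)$ of generation $j$.
Denote their union by $O$.

Earlier centers are vertices of the grid of generation $j$. So a square can be discarded
only because of a hole of radius greater than $2^{-j-2}$, and there are $O(j)$ such holes.
Hence, if $W_j$ is the union of the discarded squares of generation $j$, then
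\begin{equation}\label{eq12}
\hbox{area}(W_j\setminus O)\le Cj2^{-j}.
\end{equation}

Fix a smooth bump function of integral one that is positive exactly on the open unit disc.
Let $\theta_Q$ be its rescaling to $O_Q$, again with integral one. We choose $\phi$ so that
\[
\cl D\phi=2^{-y}\sum_Qm_Q\theta_Q\qquad(|x|\le R+1,\ 0\le y<1).
\]
To do so, solve the Dirichlet problem on $|x|\le R'$, where $R'>R+1$ and
$2R'\beta\notin\pi\bb Z$, and multiply by a fixed cutoff. Fourier series in $y$ show that
this problem is uniquely solvable. Since $\vp_jr_j^{-k}$ tends rapidly to zero for each
$k$, the function $\phi$ is smooth, and $\phi\to0$ in $C^\infty$ as $j_0\to\infty$. This
completes the definition of $\Omega$, up to the choice of $j_0$. By \eqref{eq11}, $\Sigma$
is the part of $F$ where $\zeta\notin O$.

On $U$ we use the coordinates $(\zeta,t)$. On the cover of $U$ where $y\in\bb R$, we also
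use $(\zeta,t')$, where $t'=2^yt$ is the real part of the holomorphic function
$we^{-i\beta\zeta}$. Let $\tau$ and $\tau'=2^{-y}\tau$ be dual to $t$ and $t'$, with the
convention $\hat g(\zeta,\tau')=\int ge^{-2\pi i\tau't'}dt'$. They are positive on
$\Gamma^+$. In the coordinates $(\zeta,t')$, the boundary is a graph
$\im(we^{-i\beta\zeta})=\Phi(\zeta,t')$, and
\[
L=(L\zeta)Z,\qquad Z=\partial_\zeta+a\partial_{t'},\qquad
a=\frac{i\Phi_\zeta}{1-i\Phi_{t'}} .
\]
Here $\Phi=2^y(\chi+\vartheta+\phi)$, so $\Phi_{t'}$ and its first derivatives are
$O(\chi'')$. By \eqref{eq11},
\begin{equation}\label{eq13}
|a_{t'}|\le C\lambda .
\end{equation}
Over $F$, the function $\Phi=2^y\phi$ is independent of $t'$, and $2Z=Y_1-iY_2$ with
\[
Y_1=\partial_x+\Phi_y\partial_{t'},\qquad Y_2=\partial_y-\Phi_x\partial_{t'},\qquad
\Phi_{xx}+\Phi_{yy}=\sum_{n\in\bb Z}\sum_Q2^nm_Q\theta_Q(\zeta-in).
\]
Thus the complex tangential lift of a positively oriented loop around the translate
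$O_Q+in$ returns with $t'$ decreased by $2^nm_Q$, plus the contributions of any other
enclosed holes.

We record some properties of a sequence $g_j$ that tends weakly to zero in $\cl H$. By
(iii), it tends to zero in $L^2_{\rm loc}(M\setminus\Sigma)$. A complex tangential field is
transverse to each edge of $F$, and to the surface lying over the boundary of each hole.
Integrating along its flow shows two things. The integral of $|g_j|^2$ over the
$\delta$-neighborhood of the edges is $O(\delta)$, uniformly in $j$. The traces of $g_j$ on
each of these surfaces tend to zero in $L^2$, since one side of the surface is strictly
pseudoconvex. Finally, the $L^2$-norm of $g_j$ in $t$ is bounded in $W^{1,2}$, hence in
$L^4$, as a function of $\zeta$, by \eqref{eq6}. With \eqref{eq12}, this shows that the
integral of $|g_j|^2$ over the part of $F$ above $W_j$ tends to zero.

\bigskip

We now show that $B$ is globally regular. The next lemma replaces the compactness
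estimate. It applies only to the frequencies in
\[
\Xi_{j,i}=\{0<\tau'\le8\vp_j^{-3/2}\mid\dist(m_{j,i}\tau',\bb Z)\ge1/16\}.
\]

\begin{lem}\label{lem5}
If the $g_j$ are bounded in $\cl H$ and supported in a fixed compact subset of $U$, then
\[
\int_{y\in I_i}\int_{\Xi_{j,i}}|\hat g_j(\zeta,\tau')|^2\,d\tau'\,dx\,dy\to0
\qquad(i=1,2).
\]
\end{lem}

\begin{proof}
This is clear for a constant sequence, because $\Xi_{j,i}$ moves off to infinity. So we
may assume that $g_j\to0$ weakly. By the properties just listed, we may also assume that
the $g_j$ are supported in the interior of $F$, and we may ignore the discarded squares.

Let $Q$ be a retained square of generation $j$, and let $\tau'\in\Xi_{j,i}$. The Fourier
transform turns $(Y_1,Y_2)$ into the magnetic gradient
$\nabla'=\nabla+2\pi i\tau'(\Phi_y,-\Phi_x)$. Consider a circle about $c_Q$ with radius
$\varrho\in[2^{-j}/8,2^{-j}/4]$. Apart from $O_Q$, its disc meets only holes of later
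generations, whose total mass is $O(\vp_j^5)$. The flux through the circle is therefore
$\tau'm_{j,i}+o(1)$, which has distance at least $1/20$ from $\bb Z$. Fourier series on the
circle give $\oint|\hat g_j|^2\le C\varrho^2\oint|\nabla'\hat g_j|^2$. Integrate in
$\varrho$, and apply Poincar\'e's inequality to $|\hat g_j|$, whose gradient is bounded by
$|\nabla'\hat g_j|$. We obtain
\[
\int_Q|\hat g_j|^2\le C4^{-j}\int_Q|\nabla'\hat g_j|^2 .
\]
Now sum over $Q$ and integrate in $\tau'$.
\end{proof}

We next define a function that counts the blocked turns. Let $\psi_0$ be smooth and
$1$-periodic, with $0\le\psi_0\le1$. We require that it vanish within distance $1/16$ of
$\bb Z$ and equal one at distance $\ge1/8$. Let $b_i$ be a smooth function on $\bb R$ that
increases from $0$ to $1$ within $I_i$. For $\tau'>0$, put
\[
d_j=\sum_{i=1}^2\sum_{n\in\bb Z}b_i(y-n)\,\psi_0(2^nm_{j,i}\tau').
\]
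The sum is finite, and it is invariant under $(y,\tau')\mapsto(y+1,\tau'/2)$. So $d_j$ is
a function of $\tau$ and of $y\in\bb R/\bb Z$. It vanishes for $\tau\le c/\vp_j$, and we
extend it by zero to $\tau\le0$. Summing geometric series gives
$\partial_\tau^kd_j=O(\vp_j^k)$ for $k\ge1$. By Lemma \ref{lem4},
\[
d_j\ge c_1n_j/2\qquad\hbox{for }\tau\ge8\vp_j^{-3/2}.
\]

Let $\chi_*$ be smooth, zero on $(-\infty,0]$, and one on $[1/2,\infty)$. For
$0\le k\le K_j=[c_1n_j/2]-1$, put $\chi_k=\chi_*(d_j-k)$. The derivatives of $\chi_k$ are
supported where $c/\vp_j\le\tau\le8\vp_j^{-3/2}$. In that range, a $\tau$-derivative gains
$\vp_j\le C\tau^{-2/3}$, and a $y$-derivative loses at most $C\vp_j\tau\le C\tau^{1/3}$.

Take $\Pi_0\in\Psi^0$ with kernel compactly supported in $U\times U$, microsupported in
$\{\tau>0\}$, and equal to $I$ near $\Gamma^+|_F$. Take $b\in C_0^\infty(U)$ equal to one
near $F$. Regarding $\chi_k$ as a Fourier multiplier in $t$, define
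\[
C_k=b\,\chi_k\,\Pi_0 .
\]
For each $l\ge0$, the operators $\vp_j^{-l}C_k$ form a bounded set in H\"ormander's class
$\Psi^l_{2/3,1/3}$.

Put $L'=\Lambda^{1/2}L\Lambda^{-1/2}$. We claim that there are $\delta_j\to0$ such that,
for all $k$,
\begin{equation}\label{eq14}
\|[L',C_k]g\|+\|[L',C_k^*]g\|\le\delta_j\|g\|_{\cl H}.
\end{equation}
The main term is $[L,\chi_k]$, which we compute in the coordinates $(\zeta,t')$ with
$0\le y\le1$. The one-dimensional symbol calculus gives
\[
[L,\chi_k]=(L\zeta)\big(\partial_\zeta\chi_k-a_{t'}\,\tau'\partial_{\tau'}\chi_k\big)
+R_1Z+R_2 .
\]
Here $R_1=[L\zeta,\chi_k]$ has $L^2$-norm $O(\vp_j)$. The remainder $R_2$ has $L^2$-norm
$O(\vp_j^{1/2})$, because $\tau'\partial_{\tau'}^2\chi_k=O(\vp_j^{1/2})$.

The multiplier $\partial_\zeta\chi_k$ is bounded, and it is supported where $y\in I_i$ and
$\tau'\in\Xi_{j,i}$ for some $i$. By Lemma \ref{lem5}, its norm from $\cl H$ to $L^2$ tends
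to zero, uniformly in $k$. The multiplier $\sigma=\tau'\partial_{\tau'}\chi_k$ satisfies
$|\sigma|\le C\vp_j^{1/4}|\tau'|^{1/2}$ and $\partial_{\tau'}\sigma=O(\vp_j^{1/2})$. So
\eqref{eq13} and (ii) give
\[
\|a_{t'}\sigma g\|\le C\|\sigma(\lambda g)\|+C\|[\lambda,\sigma]g\|
\le C\vp_j^{1/4}\|g\|_{\cl H}.
\]
Thus $[L,\chi_k]$, and in the same way $[\bar L,\chi_k]$, tend to zero in norm from $\cl H$
to $L^2$.

The commutators of $L$ and $\bar L$ with $b$ and $\Pi_0$ are compact from $\cl H$ to $L^2$,
by (iii). The multipliers $\chi_k$ are supported in $\tau\ge c/\vp_j$, so these terms tend
to zero in norm as well. Lastly, $L'-L\in\Psi^0$, and its commutator with $C_k$ has
negative order and therefore norm $o(1)$. The same reasoning applies to $C_k^*$. This proves
\eqref{eq14}, and it also shows that $C_k$ and $C_k^*$ are uniformly bounded on $\cl H$.

Now let $f$ be smooth, take $v$ from \eqref{eq5}, and put $u=\Lambda^{1/2}\Pi v$. By Lemma
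\ref{lem1}(b), $u\in\cl H$. Since $A$ is elliptic off $\Gamma$, the function
$L'^*L'u=\Lambda^{-1/2}A\Pi v$ is smooth. At strictly pseudoconvex points $B_bf$ is smooth,
by local regularity, and $L$ is microlocally hypoelliptic on $\Gamma^+$. So the wave front
set of $u$ lies in $\Gamma^+|_F$.

Put $u_k=C_ku$. Call a quantity negligible if it is $O(\vp_j^l)$ for every $l$, uniformly in
$k$. We have
\[
\|L'u_k\|^2=\la[L',C_k]u,L'u_k\ra+\la L'u,[C_k^*,L']u_k\ra+\la C_kL'^*L'u,u_k\ra .
\]
The last term is negligible times $\|u_k\|$. Since $\chi_{k-1}=1$ near the support of
$\chi_k$, the symbol calculus lets us replace $u$ by $u_{k-1}$ in the first two terms. The
error is negligible times $\|u_k\|_{\cl H}$. Moreover, $|u_k|_*\le C\vp_j\|u_k\|$ up to a
negligible term. Lemma \ref{lem1}(a) and \eqref{eq14} therefore give
\[
\|u_k\|_{\cl H}\le C\delta_j\|u_{k-1}\|_{\cl H}+\hbox{negligible}\qquad(1\le k\le K_j).
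\]
Because $\delta_j\to0$ and $K_j$ is comparable to $n_j$, the factor $(C\delta_j)^{K_j}$ is
negligible. So $\|u_{K_j}\|$ is negligible.

But $\chi_{K_j}=1$ for $\tau\ge8\vp_j^{-3/2}$. Hence the part of $u$ at frequencies above
$C\vp_j^{-3/2}$ has norm $O(\vp_j^l)$ for every $l$. Since $\vp_{j+1}=\vp_j^6$, the function
$u$ is smooth. Then $\Pi B_bf$ is smooth by \eqref{eq5}, and so is the CR function $B_bf$.
Thus $B$ is globally regular.

\bigskip

It remains to show that $B$ is unbounded on $W^{1/2+\nu}$ if $j_0$ is large. Let $\cl H_0$
be the space of $u\in\cl H$ that vanish almost everywhere off $\Sigma$. For such $u$, the
functions $X_iu$ also vanish almost everywhere off $\Sigma$. By \eqref{eq2},
$D_\kappa u=-\Delta_\kappa u$ for $u\in\cl H_0$. Put
\[
\cl E_\kappa(u,g)=\sum_i\la(X_i+\kappa\omega_i)u,(X_i+(1-\kappa)\omega_i)g\ra
=-\la\Delta_\kappa u,g\ra .
\]
The next lemma transfers estimates at the special frequencies, where the holes have
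integer flux, to the Dirichlet problem on $\Sigma$.

\begin{lem}\label{lem6}
If $B$ is bounded on $W^{1/2+\nu}$, then $\cl E_\kappa$ defines an isomorphism from
$\cl H_0$ to its dual for $-\nu\le\kappa\le1+\nu$.
\end{lem}

\begin{proof}
Let $u_j\to0$ weakly in $\cl H_0$. Apply Lemma \ref{lem2} to $\Lambda^{-\kappa}u_j$ and to
$\Lambda^{-\kappa}\bar u_j$, and use \eqref{eq3}. By (iii), $[D_\kappa,\Pi]$ is compact from
$\cl H$ to $\cl K$, and $I-\Pi-\bar\Pi$ is compact from $\cl H$ to $L^2$. We obtain
\begin{equation}\label{eq15}
\limsup\|u_j\|\le C\limsup\|\Delta_\kappa u_j\|_{\cl K}.
\end{equation}

Let $\Sigma_j$ be $F$ with the holes of generation $\le j$ removed. Let $\Phi^j$ be the
contribution of these holes to $\Phi$. On the cover of $\Sigma_j$, for $|y|\le n_j/2$,
define
\[
e_j=\exp\Big(2\pi i\vp_j^{-2}\Big(t'-\int^\zeta\Phi^j_y\,dx-\Phi^j_x\,dy\Big)\Big).
\]
The form being integrated is closed, and its periods are generated by the numbers
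$2^nm_Q$. These are integer multiples of $\vp_j^2$, so $e_j$ is single-valued. On a bounded
range of $y$ we have $\nabla(\Phi-\Phi^j)=O(\vp_j^5)$, so $X_ie_j\to0$ uniformly there.

Given $\delta>0$, choose a real $b_\delta\in C_0^\infty(\bb R)$ with
\[
\sum_nb_\delta(y+n)^2=1,\qquad\sum_nb_\delta'(y+n)^2\le\delta^2 .
\]
A widely dilated bump function, suitably normalized, will do. Let $\Theta_j$ be the sum of
$b_\delta(y)e_j$ over the sheets of the cover, extended smoothly from $\Sigma_j$ to $M$. On
$\Sigma_j$, the functions $\Theta_j$ and $X_i\Theta_j$ are bounded uniformly in $j$. The
summands have the $t$-frequencies $2^{y+n}\vp_j^{-2}$, and these and their differences tend
to infinity. By the Riemann--Lebesgue lemma, every $g\in L^2(\Sigma)$ satisfies
\begin{equation}\label{eq16}
\Theta_jg\to0\hbox{ weakly},\qquad\|\Theta_jg\|\to\|g\|,\qquad
\limsup\|(X_i\Theta_j)g\|\le C\delta\|g\| .
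\end{equation}

Let $u\in\cl H_0$, and put $u_j=\Theta_ju$. Then $u_j\to0$ weakly in $\cl H_0$. Choose unit
vectors $g_j\in\cl H$ with $\cl E_\kappa(u_j,g_j)=\|\Delta_\kappa u_j\|_{\cl K}$. Pass to a
subsequence along which these numbers tend to their upper limit. Subtracting a weak limit,
we may assume that $g_j\to0$ weakly, with $\|g_j\|_{\cl H}\le2$. After taking a further
subsequence, let $G$, $G_i'$ and $G_i''$ be the weak limits in $L^2$ of
\[
1_{\Sigma_j}\bar\Theta_jg_j,\qquad1_{\Sigma_j}\bar\Theta_jX_ig_j,\qquad
1_{\Sigma_j}(X_i\bar\Theta_j)g_j .
\]
They vanish off $\Sigma$. By \eqref{eq16} and duality, $\|G\|+\|G_i'\|\le C$ and
$\|G_i''\|\le C\delta$.

We claim that $X_iG=G_i'+G_i''$. Integrate by parts over $\Sigma_j$ against a smooth test
function. The boundary terms from the edges, and from any fixed hole, tend to zero, because
the traces of $g_j$ do. A hole of generation $k$ contributes at most $C_\delta r_k^{1/2}$.
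Indeed, by \eqref{eq6} it suffices to note that
\[
\oint_{bO_Q}|f|\le C\int_{O_Q}(|\nabla f|+|f|/r_k)\le Cr_k^{1/2}\|f\|_{W^{1,2}} .
\]
Since $\sum4^kr_k^{1/2}<\infty$, the sum of all the boundary terms tends to zero. This
proves the claim.

So $G\in\cl H_0$, with norm bounded independently of $\delta\le1$, and
\[
\lim\cl E_\kappa(u_j,g_j)=\cl E_\kappa(u,G)+O(\delta)\|u\|_{\cl H}.
\]
Combine this with \eqref{eq15} and \eqref{eq16}, and let $\delta\to0$. We get
$\|u\|\le C\|\cl E_\kappa(u,\cdot)\|_{\cl H_0'}$. Because
$\re\cl E_\kappa(u,u)\ge c\|u\|_{\cl H}^2-C\|u\|^2$, the same bound holds for
$\|u\|_{\cl H}$. The adjoint form is $\cl E_{1-\kappa}$, and the lemma follows.
\end{proof}

Assume now that $B$ is bounded on $W^{1/2+\nu}$. The inverses in Lemma \ref{lem6} are then
uniformly bounded, by continuity in $\kappa$. Call a real $u\in\cl H_0$ a
$\kappa$-subsolution if $\cl E_\kappa(u,g)\le0$ for all $g\ge0$ in $\cl H_0$. The positive
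part $u_+$ of a subsolution is again one, as is seen by testing with $g\min(u_+/\vp,1)$ for
bounded $g$. We claim that every nonnegative $\kappa$-subsolution vanishes, for all
$\kappa\in[-\nu,1/2]$.

For $\kappa=1/2$, the form is nonnegative and invertible, hence positive definite, and the
claim holds. Suppose it holds for $\kappa$, and let $u\ge0$ be a $\kappa'$-subsolution.
Testing against $u$ gives $\|u\|_{\cl H}\le C\|u\|$. Let $\tilde u\in\cl H_0$ solve
\[
\cl E_\kappa(\tilde u,\cdot)=(\cl E_\kappa-\cl E_{\kappa'})(u,\cdot).
\]
Then $(u-\tilde u)_+$ is a $\kappa$-subsolution, so $0\le u\le\tilde u$. Hence
$\|u\|\le\|\tilde u\|\le C|\kappa-\kappa'|\,\|u\|$, and $u=0$ if $|\kappa-\kappa'|$ is less
than a fixed constant. Finitely many such steps prove the claim.

We reach a contradiction by constructing a nonzero nonnegative $(-\nu)$-subsolution. Work on
$F$ in the coordinates $(\zeta,t)$, where
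\[
Y_1=\partial_x+2^{-y}\Phi_y\partial_t,\qquad
Y_2=\partial_y-\beta t\partial_t-2^{-y}\Phi_x\partial_t .
\]
Put $e^h=\theta(\partial_t)$. Modulo smooth multiples of $\lambda$, the definition of
$\omega$ gives $\omega=(L\zeta)(Zh+i\beta/2)$, and \eqref{eq1} gives
$\bar L(L\zeta)=\bar\omega L\zeta$. Consequently,
\begin{equation}\label{eq17}
\Delta_{-\nu}=\tfrac14|L\zeta|^2e^{\nu h}\cl Me^{-\nu h},\qquad
\cl M=Y_1^2+(Y_2+\beta\nu)^2,
\end{equation}
up to a combination of $X_1$, $X_2$ and $I$ whose coefficients vanish on $\Sigma$. This
error annihilates $\cl H_0$.

By the choice of $R$, there is $\gamma$ with $\pi/(2R)<\gamma<\min(\beta\nu,\pi/R)$. Take
$c_0\in(0,1)$ with $\cos\gamma R+c_0<0$, and put
\[
S_0=\cos\gamma x+c_0-3(t^2+\delta^2)^{\nu/2}.
\]
The set $\{S_0\ge0\}$ is compact in the interior of $F$. For $\phi=0$, we have
\[
\cl MS_0=(\beta^2\nu^2-\gamma^2)(\cos\gamma x+c_0)+\gamma^2c_0+O(\delta^\nu),
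\]
because $t\partial_t-\nu$ annihilates $|t|^\nu$. Fix $\delta$ small. For large $j_0$, it
follows that $\cl MS_0\ge\gamma^2c_0/2$ on $\{S_0\ge0\}$. Also $S_0>1/2$ on an open set
that does not depend on $j_0$.

We now remove the holes. Let $\ell_0\ge0$ be smooth on $\bb C\setminus\{0\}$, equal to
$\log(1/|\zeta|)$ near $0$, and supported in $|\zeta|<1/8$. For $0\le y<1$, put
\[
G_J(\zeta)=6\cdot2^{-\nu y}\sum_{j=j_0}^J5^{-j}
\sum_{Q\text{ of generation }j}\ell_0(\zeta-c_Q).
\]
Then $G_J\ge2>S_0$ on the holes of generation $\le J$. On functions of $\zeta$ alone,
$\cl M=2^{-\nu y}(\partial_x^2+\partial_y^2)2^{\nu y}$. So $|\cl MG_J|\le C(4/5)^{j_0}$ away
from the centers. Also $\|G_J\|_{L^1}\le C(4/5)^{j_0}$.

For large $j_0$, the Lipschitz functions $S_J=(S_0-G_J)_+$ therefore satisfy
$\cl MS_J\ge0$ in the sense of distributions. Testing this inequality against $S_J$ shows
that they are bounded in $\cl H$. They decrease to a function $S$, which is not zero
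because $G_J$ is small in $L^1$. This function vanishes on all the holes, so it belongs to
$\cl H_0$, and it satisfies $\cl MS\ge0$. By \eqref{eq17}, $e^{\nu h}S$ is a nonzero
nonnegative $(-\nu)$-subsolution. This contradicts the claim above. Hence $B$ is unbounded
on $W^{1/2+\nu}$, and the theorem is proved.

\bigskip
\bigskip

\n{\large References:}

\begin{enumerate}
\item\label{AY}
Masanori Adachi and Jihun Yum, Diederich--Forn\ae ss and Steinness indices for abstract CR
manifolds, arXiv:2003.01330.
\item\label{Ba}
David E.\ Barrett, Behavior of the Bergman projection on the Diederich--Forn\ae ss worm,
Acta Math.\ {\bf 168}, 1992, pp.~1--10.
\item\label{BL}
Steve Bell and Ewa Ligocka, A simplification and extension of Fefferman's theorem on
biholomorphic mappings, Invent.\ Math.\ {\bf 57}, 1980, pp.~283--289.
\item\label{BC}
Bo Berndtsson and Philippe Charpentier, A Sobolev mapping property of the Bergman kernel,
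Math.\ Z.\ {\bf 235}, 2000, pp.~1--10.
\item\label{BSh}
Harold P.\ Boas and Mei-Chi Shaw, Sobolev estimates for the Lewy operator on weakly
pseudoconvex boundaries, Math.\ Ann.\ {\bf 274}, 1986, pp.~221--231.
\item\label{BS1}
Harold P.\ Boas and Emil J.\ Straube, Equivalence of regularity for the Bergman projection
and the $\bar\partial$-Neumann operator, Manuscripta Math.\ {\bf 67}, 1990, pp.~25--33.
\item\label{BS2}
Harold P.\ Boas and Emil J.\ Straube, De Rham cohomology of manifolds containing the points
of infinite type, and Sobolev estimates for the $\bar\partial$-Neumann problem, J.\ Geom.\
Anal.\ {\bf 3}, 1993, pp.~225--235.
\item\label{BdM}
Louis Boutet de Monvel, Boundary problems for pseudo-differential operators, Acta Math.\
{\bf 126}, 1971, pp.~11--51.
\item\label{CS}
So-Chin Chen and Mei-Chi Shaw, {\em Partial Differential Equations in Several Complex
Variables}, American Mathematical Society/International Press, 2001.
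\item\label{Ch}
Michael Christ, Global $C^\infty$ irregularity of the $\bar\partial$-Neumann problem for
worm domains, J.\ Amer.\ Math.\ Soc.\ {\bf 9}, 1996, pp.~1171--1185.
\item\label{CF}
Michael Christ and Siqi Fu, Compactness in the $\bar\partial$-Neumann problem, magnetic
Schr\"odinger operators, and the Aharonov--Bohm effect, Adv.\ Math.\ {\bf 197}, 2005,
pp.~1--40.
\item\label{DF}
Klas Diederich and John Erik Forn\ae ss, Pseudoconvex domains: an example with nontrivial
Nebenh\"ulle, Math.\ Ann.\ {\bf 225}, 1977, pp.~275--292.
\item\label{E}
Paul Erd\H os, On the smoothness properties of a family of Bernoulli convolutions, Amer.\
J.\ Math.\ {\bf 62}, 1940, pp.~180--186.
\item\label{Ka}
Jean-Pierre Kahane, Sur la distribution de certaines s\'eries al\'eatoires, Bull.\ Soc.\
Math.\ France, M\'emoire {\bf 25}, 1971, pp.~119--122.
\item\label{K1}
J.J.\ Kohn, The range of the tangential Cauchy--Riemann operator, Duke Math.\ J.\ {\bf 53},
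1986, pp.~525--545.
\item\label{K2}
J.J.\ Kohn, Quantitative estimates for global regularity, {\em Analysis and Geometry in
Several Complex Variables}, G.\ Komatsu and M.\ Kuranishi, eds., Birkh\"auser, 1999.
\item\label{KN}
J.J.\ Kohn and L.\ Nirenberg, Non-coercive boundary value problems, Comm.\ Pure Appl.\
Math.\ {\bf 18}, 1965, pp.~443--492.
\item\label{L}
Bingyuan Liu, The Diederich--Forn\ae ss index I: for domains of non-trivial index, Adv.\
Math.\ {\bf 353}, 2019, pp.~776--801.
\item\label{LS}
Bingyuan Liu and Emil J.\ Straube, Diederich--Forn\ae ss index and global regularity in the
$\bar\partial$-Neumann problem: domains with comparable Levi eigenvalues, preprint 2022.
\item\label{M}
Peter Matheos, A Hartogs domain with no analytic discs in the boundary for which the
$\bar\partial$-Neumann problem is not compact, University of California Los Angeles Ph.D.\
Thesis, 1997.
\item\label{St1}
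Emil J.\ Straube, Geometric conditions which imply compactness of the
$\bar\partial$-Neumann operator, Ann.\ Inst.\ Fourier {\bf 54}, 2004, pp.~699--710.
\item\label{St2}
Emil J.\ Straube, {\em Lectures on the $\cl L^2$-Sobolev Theory of the
$\bar\partial$-Neumann Problem}, European Mathematical Society, 2010.
\item\label{St3}
Emil J.\ Straube, Regularity in the $\bar\partial$-Neumann problem, D'Angelo forms, and
Diederich--Forn\ae ss index, arXiv:2504.03562.
\item\label{Y}
Jihun Yum, CR-invariance of the Steinness index, arXiv:1908.01214.
\end{enumerate}

\end{document}
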